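\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theo}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\Sc}{\mathbb S}
\newcommand{\Hs}{\mathcal H}
\newcommand{\E}{\mathcal E}
\newcommand{\Nl}{\mathcal N}
\newcommand{\eps}{\varepsilon}
\newcommand{\lp}{\lessapprox}
\renewcommand{\Re}{\operatorname{Re}}

\title{Polynomial growth and weak turbulence for the cubic wave equation on the unit ball of $\R^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For the radial defocusing cubic wave equation on the unit ball of $\R^3$, the solutions that are typical for the Gibbs measure grow at most like $\sqrt{\log t}$. We prove that, in the same phase space, the solutions that are typical in the sense of Baire grow like a power of $t$ along a sequence of times. The same holds in $H^s$ for $\frac12<s<1$. For every $s>1$, we construct smooth solutions which start arbitrarily small in $H^s$ and become arbitrarily large in polynomial time.
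\end{abstract}

\tableofcontents

\section{Introduction}

The purpose of this paper is to show that the cubic wave equation on the unit ball is weakly turbulent, although the solutions selected by its Gibbs measure are recurrent and almost bounded. We consider
\begin{equation}\label{nlw}
\left\{\begin{array}{ll}
\partial_t^2f-\Delta f+f^3=0, & (t,x)\in\R\times B^3,\\
(f,\partial_tf)|_{t=0}=(f_0,f_1), & f|_{\partial B^3}=0,
\end{array}\right.
\end{equation}
with $f$ real and radial, and we write $\vec f=(f,\partial_tf)$. For $s\le1$, let $\Hs^s$ be the space of radial pairs in $D((-\Delta)^{s/2})\times D((-\Delta)^{(s-1)/2})$. The energy is conserved and controls the norm of $\Hs^1$, and $s=\frac12$ is critical for the scaling. For $4<p<6$, let $X_p$ be the Banach space of radial data whose free evolution $f_{\rm lin}$ satisfies
$$\|(f_0,f_1)\|_{X_p}:=\|f_{\rm lin}\|_{L^p([0,2]\times B^3)}<\infty .$$

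Let $\mu$ be the law of $(\sum_n\frac{g_n}{\pi n}e_n,\sum_ng_n'e_n)$, where the $e_n$ are the normalized radial eigenfunctions and the $g_n,g_n'$ are independent standard Gaussian variables. The Gibbs measure $\rho$ is proportional to $\exp(-\frac14\|f_0\|_{L^4}^4)\,d\mu$. The starting point is the following result of \cite{BT,dS}.

\begin{theo}[Burq--Tzvetkov, de Suzzoni]\label{thA}
The measure $\rho$ is carried by $X_p$. Almost every datum has a global solution, the flow preserves $\rho$, and almost surely $\|\vec f(t)\|_{X_p}\le C(f_0,f_1)\sqrt{\log(2+|t|)}$.
\end{theo}

The last bound is a consequence of the invariance, of the Gaussian tail of the norm and of the local theory. Higher powers were treated in \cite{BB}. Theorem \ref{thA} leaves two questions open. Is the slow growth a property of the equation, or only of the measure? And what happens to smooth solutions, which the measure does not see? We prove the following results.

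\begin{theo}\label{thB}
Let $\mathcal Y=X_p$ with $4<p<6$, or $\mathcal Y=\Hs^s$ with $\frac12<s<1$. There are $\nu>0$ and a dense $G_\delta$ subset of $\mathcal Y$ such that, for all data in this set, the solution of \eqref{nlw} is global and
$$\limsup_{t\to+\infty}\frac{\|\vec f(t)\|_{\mathcal Y}}{|t|^{\nu}}=\limsup_{t\to-\infty}\frac{\|\vec f(t)\|_{\mathcal Y}}{|t|^{\nu}}=\infty .$$
\end{theo}

\begin{theo}\label{thC}
Let $s>1$. There is $C$ such that for all $0<\delta\le1\le K$ one can find radial $f_0,f_1\in C_c^\infty(B^3)$ and a time $0<T\le C(K/\delta)^C$ for which the smooth global solution of \eqref{nlw} satisfies
$$\|\vec f(0)\|_{H^s\times H^{s-1}(B^3)}\le\delta,\qquad\|\vec f(T)\|_{H^s\times H^{s-1}(B^3)}\ge K .$$
\end{theo}

Thus, in $X_p$, measure and category give opposite pictures of the flow. Moreover, among the exponents $s>\frac12$, the energy exponent $s=1$ is the only one for which small solutions stay small.

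Let us also say what is not proved. The solutions of Theorem \ref{thB} have infinite energy, as do those of Theorem \ref{thA}, and we do not optimize $\nu$. For $s>1$ we obtain arbitrarily large growth, but not a single unbounded orbit.

\smallskip

The problem of the growth of Sobolev norms was raised by Bourgain \cite{B00}, who had obtained growth for a wave equation with a spectrally modified Laplacian \cite{B96}. For the cubic Schr\"odinger equation on the square torus, the analogue of Theorem \ref{thC} is due to Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT}; see \cite{GK} for time estimates. Chen has recently constructed unbounded orbits for that equation and for the half-wave equation on the circle \cite{Ch1,Ch2}. For second order wave equations, Kehle and Moschidis \cite{KM} proved arbitrarily large finite growth for cubic quasilinear models on Schwarzschild--anti-de Sitter spacetimes and on the hemisphere. We know of no earlier growth result for \eqref{nlw}, in finite or in infinite time.

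Our proof goes through the \emph{conformal flow}. This resonant system was derived by Bizo\'n, Craps, Evnin, Hunik, Luyten and Maliborski \cite{BCE} for the cubic wave equation on the three-sphere. They found periodic exchanges of energy and conjectured that the system is integrable. Its ground states were studied in \cite{BHP}, and its additional symmetry in \cite{BBE}. We show that it also governs concentrated waves in the ball, in the presence of any solution of much smaller energy.

The growth mechanism is the following. The ground states are parametrized, up to amplitude and phase, by the hyperbolic disc, and they concentrate as the parameter approaches the boundary. We add to a ground state a wave of very high frequency $k$. If this wave has large energy, it pushes the ground state along a geodesic, and for $s<1$ it costs almost nothing in $H^s$. This gives Theorem \ref{thB}. In return, the ground state slowly displaces the fast wave, which changes the frequency of the latter in the ball by a large factor. This gives Theorem \ref{thC}. Both effects take about $k^2$ periods of the ground state, so a direct stability estimate would lose a factor $e^{Ck^2}$. We avoid this loss by working in a moving frame at the critical regularity, and by building the fast wave from the \emph{exact} modulation parameters of the solution.

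Several tools are borrowed. The Baire argument follows Hani \cite{Ha} and G\'erard--Grellier \cite{GG}. The splitting of Section 2.3 is a variant of Bourgain's high--low decomposition \cite{B98}, and the normal form is of Shatah's type \cite{Sh}. Related mechanisms are the exchange between two solitons in \cite{GLPR} and the transport of high frequencies by low modes in \cite{MM}.

\paragraph{Plan of the paper.} The first part recalls the Cauchy theory and reduces \eqref{nlw} to the conformal flow with a small forcing term. The second part describes a ground state carrying a fast wave, for every such forcing term. The last part chooses the fast wave in two ways and deduces Theorems \ref{thB} and \ref{thC}.

\section{From the cubic wave equation to the conformal flow}

\subsection{Profiles and known results}

Let $\T=\R/2\Z$, where $|x|$ denotes the distance to $2\Z$, and let $\Sc=\R/2\pi\Z$. On both circles, $g_n$ denotes the $n$-th Fourier coefficient of $g$, Lebesgue norms are normalized, and
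$$\|g\|_a^2=\sum_{n\ne0}|n|^{2a}|g_n|^2 .$$
Additive constants are ignored when they play no role.

Put $w=rf$, extend it to an odd function of $r\in\T$, and let $W(r)=|r|^{-2}$. Then \eqref{nlw} and its energy become
$$w_{tt}-w_{rr}+Ww^3=0,\qquad\E(w)=\int_0^1\Big(\frac{w_t^2+w_r^2}2+\frac{Ww^4}4\Big)dr .$$
The \emph{profile} of $w$ is the real function $G(t,\cdot)$ on $\T$ defined by $\partial_xG(t,x)=\frac12(w_t+w_r)(t,x-t)$. One has
\begin{equation}\label{prof}
w(t,r)=G(t,t+r)-G(t,t-r),\qquad\partial_t\partial_xG(t,x)=\tfrac12(w_{tt}-w_{rr})(t,x-t).
\end{equation}
At times $t\in2\Z$, we identify the Cauchy data with their profile. Then
$$\|\vec f\|_{\Hs^s}\simeq\|G\|_s,\qquad\|\vec f\|_{X_p}^p\simeq\iint\frac{|G(x)-G(x')|^p}{|x-x'|^{p-2}}\,dx\,dx' .$$
When $\mathcal Y=X_p$ we set $s=\frac32-\frac4p$. In both cases of Theorem \ref{thB}, $\Hs^1$ is dense in $\mathcal Y$, and the Sobolev embeddings on $\T$ give
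\begin{equation}\label{emb}
[G]_\alpha:=\sup_{x\ne x'}\frac{|G(x)-G(x')|}{|x-x'|^\alpha}\lesssim\|\vec f\|_{\mathcal Y}\lesssim\|G\|_s,\qquad\alpha=s-\tfrac12\in(0,\tfrac12).
\end{equation}

\begin{proposition}\label{cauchy}
Data in $\Hs^1$ have global solutions with constant energy, and these are smooth if the data are in $C_c^\infty(B^3)$. The problem is locally well posed in $\mathcal Y$. In particular, for each $t$, the set of data in $\mathcal Y$ whose solution exists up to time $t$ is open, it contains $\Hs^1$, and $\vec f(t)\in\mathcal Y$ is a continuous function on this set.
\end{proposition}

The first assertion is classical. For $X_p$, the second one is the contraction argument of \cite{BT}, recalled in \cite[Section 3.1]{dS}, with uniqueness in $L^p_{t,x}$. For $\Hs^s$, it is the usual contraction in $L^{6/(1+s)}_tL^{6/(2-s)}_x$, based on the radial Strichartz inequalities of \cite{BT}, which are those of $\R^3$.

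\subsection{The conformal flow}

For a function $g$ on $\Sc$, write $\delta g=g(\theta)-g(\theta')$ and $d=|e^{i\theta}-e^{i\theta'}|$, and set
$$\Nl(g)(\theta)=\frac1{2\pi}\int_\Sc\frac{|\delta g|^2\,\delta g}{d^2}\,d\theta' .$$
Since $|\delta g|\lesssim\|g\|_1d^{1/2}$, we have
\begin{equation}\label{lip}
\|\Nl(g)-\Nl(\tilde g)\|_{L^\infty}\lesssim(\|g\|_1+\|\tilde g\|_1)^2\|g-\tilde g\|_1 .
\end{equation}
Symmetrizing in $(\theta,\theta')$ and using the variables $(\theta\pm\theta')/2$ gives
\begin{equation}\label{four}
\Nl(g)_n=\sum_{n+j=l+m}S_{njlm}\,\bar g_jg_lg_m,\qquad S_{njlm}=\frac2\pi\int_0^\pi\frac{\sin nr\,\sin jr\,\sin lr\,\sin mr}{\sin^2r}\,dr .
\end{equation}
For positive indices, $S_{njlm}=\min(n,j,l,m)$ if $n+j=l+m$, and $S_{njlm}=0$ if one index is the sum of the three others \cite[Section 2]{BCE}. For all indices, $|S_{njlm}|\le2|nj|^{1/2}$ by Cauchy--Schwarz.

We call $u$ \emph{holomorphic} if it has only positive frequencies. Then $\Nl(u)$ is holomorphic. With $D=-i\partial_\theta$, the conformal flow is $\partial_\tau u=-iD^{-1}\Nl(u)$, and $e^{i(\theta-\tau)}$ is a ground state.

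\begin{lemma}\label{basic}
Let $u,H,q\in H^1(\Sc)$ be holomorphic.
\begin{enumerate}
\item[(i)] $\Nl(u+\bar u)=6\Re\Nl(u)$, and $\Re\langle\Nl(u),\partial_\theta u\rangle=0$.
\item[(ii)] If $\gamma$ is a M\"obius transformation of $\Sc$, then $\|g\circ\gamma\|_{1/2}=\|g\|_{1/2}$ and $\Nl(g\circ\gamma)=|\gamma'|\,\Nl(g)\circ\gamma$.
\item[(iii)] $\|\Nl(H)\|_{-1/2}\lesssim\|H\|_{L^\infty}^2\|H\|_{1/2}$, and
$$\|\Nl(H+q)-\Nl(H)\|_{-1/2}\lesssim\big(\|H\|_{L^\infty}^2+\|q\|_{1/2}^2\big)\|q\|_{1/2}.$$
\end{enumerate}
\end{lemma}

\begin{proof}
Both parts of (i) follow from \eqref{four}; for the second one, $\sum n\bar u_n\Nl(u)_n$ is real by symmetry. The measure $d\mathfrak m=(2\pi d)^{-2}d\theta\,d\theta'$ is M\"obius invariant and $\|g\|_{1/2}=\|\delta g\|_{L^2(\mathfrak m)}$, which gives (ii). Finally,
$$\langle\Nl(g),\psi\rangle=\frac12\int|\delta g|^2\,\delta g\,\overline{\delta\psi}\,d\mathfrak m .$$
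For holomorphic $g$ one has $\langle\Nl(g),g\rangle\le\|g\|_{1/2}^4$ by \cite[Theorem 2]{BHP}, so $\|\delta g\|_{L^4(\mathfrak m)}\lesssim\|g\|_{1/2}$. Now (iii) follows from H\"older's inequality.
\end{proof}

\begin{definition}
A \emph{$k$-approximate solution} is a continuous, piecewise $C^1$ curve $u(\tau)$ of holomorphic $H^1$ functions such that
$$\partial_\tau u=-iD^{-1}\Nl(u)+e,\qquad\|e(\tau)\|_1\le k^{-5}.$$
\end{definition}

\subsection{Approximation of the wave flow}

For $\lambda\ge1$, define $\theta_\lambda:\T\to\Sc$ by $\tan(\theta_\lambda(x)/2)=-\lambda\tan(\pi x/2)$. This is an orientation reversing M\"obius map, and
$$J(x)=J_\lambda(x):=|\theta_\lambda'(x)|\simeq\lambda\langle\lambda|x|\rangle^{-2}.$$
If $\theta=\theta_\lambda(x)$ and $\theta'=\theta_\lambda(x')$, then
\begin{equation}\label{cross}
\frac{J(x)J(x')}{d^2}=\frac{\pi^2}{|e^{i\pi x}-e^{i\pi x'}|^2}=\frac1{|x-x'|^2}+O(1),\qquad d\simeq|x-x'|\sqrt{J(x)J(x')}.
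\end{equation}

\begin{proposition}\label{reduc}
Let $k$ be large, and let $u_0$ be holomorphic with $\|u_0\|_1\le k$. Let $A>0$, $\lambda$ and $z\in\Hs^1$ satisfy
$$A\le k^{-10},\qquad\lambda\ge k^{20},\qquad\E(z)^{1/2}\le y_*:=k^{-10}A\lambda^{1/2}(\log\lambda)^{-2}.$$
Let $w$ be the solution with data $z+2A\Re u_0\circ\theta_\lambda$, and put $\tau_n=6\pi A^2n$. There is a $k$-approximate solution $u$ on $[0,k^3]$, with $u(0)=u_0$ and $\|u\|_1\le2k$, such that for $\tau_n\le k^3$ the profile of $w$ at time $2n$ equals
$$2A\Re u(\tau_n)\circ\theta_\lambda+Z_n,\qquad\|Z_n\|_1\lesssim\E(z)^{1/2}.$$
\end{proposition}

\begin{proof}
Write $w=v+\zeta$, where $\zeta$ has data $z$ and
\begin{equation}\label{split}
v_{tt}-v_{rr}=-W(v^3+3v^2\zeta),\qquad\zeta_{tt}-\zeta_{rr}+W\zeta^3=-3Wv\zeta^2 .
\end{equation}
With $\zeta=w-v$, the first equation is a cubic equation for $v$, which can be solved as long as $v$ is bounded in the energy space. Write the profile of $v$ as $G(t)=Ag(t)\circ\theta_\lambda$, and let $y=\E(\zeta)^{1/2}$, so that $|\zeta(t,r)|\lesssim y|r|^{1/2}$. We work with $0\le t\le k^3/(3\pi A^2)+2$, under the bootstrap assumptions $\|g(t)\|_1\le4k$ and $y\le2y_*$.

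\emph{The background.} The energy identity gives $|y'|\lesssim y^2\|v/r\|_{L^2(0,1)}$. By \eqref{prof}, \eqref{cross} and Hardy's inequality on $\Sc$,
$$\|v/r\|_{L^2(0,1)}^2\lesssim\int_\T\frac{|G(t,x')-G(t,t)|^2}{|x'-t|^2}\,dx'\lesssim A^2J(t)\sup_\theta\int_\Sc\frac{|\delta g|^2}{d^2}\,d\theta'\lesssim A^2k^2J(t).$$
Since $\int_\T J^{1/2}\lesssim\lambda^{-1/2}\log\lambda$, each time period multiplies $y$ by at most $\exp(Ck^{-9}A^2)$. There are $O(k^3A^{-2})$ periods. Hence $y\le\frac32\E(z)^{1/2}$.

\emph{One period of the concentrated wave.} Put $x'=2t-x$, $\theta=\theta_\lambda(x)$ and $\theta'=\theta_\lambda(x')$. By \eqref{prof}, $v(t,x-t)=A\,\delta g(t)$ and
\begin{equation}\label{geq}
\partial_t\partial_\theta g(t,\theta)=\frac{W(x-t)}{2J(x)}\Big(A^2(\delta g)^3+3A(\delta g)^2\,\zeta(t,x-t)\Big).
\end{equation}
When $t$ runs over $[2n,2n+2]$, the point $x'$ runs twice over $\T$. Also $|x-x'|\le2|x-t|$ and $|\delta g|\lesssim kd^{1/2}$. By \eqref{cross}, the absolute value of the cubic term in \eqref{geq} has time integral
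$$\lesssim A^2k^3\int_\Sc d^{-1/2}d\theta'\lesssim A^2k^3 .$$
For the other term, the corresponding bound is
$$Ak^2y_*\,J(x)^{-1/2}\,\big(J^{1/2}*|\cdot|^{-1/2}\big)(x).$$
Split the kernel $|\cdot|^{-1/2}$ at $1/\lambda$. Young's inequality then bounds the convolution in $L^2(\T)$ by $C\lambda^{-1/2}(\log\lambda)^{3/2}$. As $d\theta=J\,dx$, this term contributes $O(A^2k^{-8})$ in $L^2(\Sc)$.

It follows that $\|g(t)-g(2n)\|_1\lesssim A^2k^3$ during the period. We may therefore replace $g(t)$ by $g(2n)$ in the cubic term, with an error $O(A^4k^5)$. The time integral of the frozen term is exactly
$$\frac{A^2}{J(x)}\int_\T(\delta g(2n))^3\Big(\frac1{|x-x'|^2}+\frac1{(2-|x-x'|)^2}\Big)dx' .$$
By \eqref{cross}, this equals $2\pi A^2\Nl(g(2n))$ up to an error bounded by
$$CA^2k^3\int_\Sc\frac{d^{3/2}}{J(x)J(x')}\,d\theta'\lesssim A^2k^3\int_\Sc d^{-1/2}\big(|x|^2+|x'|^2\big)\,d\theta' .$$
Since $\int_\T|x|^4J\,dx\lesssim\lambda^{-1}$, this error is $O(A^2k^3\lambda^{-1/2})$ in $L^2(\Sc)$. Altogether,
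\begin{equation}\label{step}
\partial_\theta\big(g(2n+2)-g(2n)\big)=2\pi A^2\Nl(g(2n))+O_{L^2}(A^2k^{-7}).
\end{equation}

\emph{Conclusion.} Let $u(\tau_n)$ be the positive frequency part of $g(2n)$, and let $u$ be affine between the $\tau_n$. By \eqref{step}, \eqref{lip} and Lemma \ref{basic}(i), $u$ is a $k$-approximate solution. By the same lemma, $\frac d{d\tau}\|u\|_1\le k^{-5}$, so $\|u\|_1\le k+1$. This improves the assumption on $g$ and closes the bootstrap. We take for $Z_n$ the profile of $\zeta$ at time $2n$.
\end{proof}

\section{A ground state carrying a fast wave}

Throughout this section $\eta>0$ is small, and we are given $\beta$, $\sigma_1$ and a smooth function $b_0:\Sc\to[0,1]$ such that
\begin{equation}\label{param}
\eta\le\beta,\qquad0<\sigma_1\le\log(1/\eta),\qquad\beta e^{4\sigma_1}\le\tfrac18,\qquad|\partial_\theta^jb_0|\le C_j\eta^{-j}.
\end{equation}
We write $U\lp V$ if $U\le\eta^{-C}V$ with $C$ independent of $\eta,\beta,\sigma_1,k$. The constants in $\lesssim$ are also independent of these parameters. The frequency $k$ is an integer with $k\ge\eta^{-M_0}$, where $M_0$ is a large constant. We set
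$$\eps=\frac1{\beta k^2},\qquad\sigma=\eps\tau,\qquad k_0=\tfrac12e^{-2\sigma_1}k .$$
Thus $k^{-2}\le\eps\lp k^{-2}$, $k\lp k_0$ and $\sigma_1/\eps\le k^3$. Let $P$ and $\Pi$ be the projections on the frequencies $n\ge3$ and $n\ge k_0$. We study a $k$-approximate solution with
\begin{equation}\label{data}
u(0)=e^{i\theta}+\Pi\big(\sqrt\eps\,b_0e^{ik\theta}\big).
\end{equation}

\subsection{Toolbox}

\paragraph{The moving frame.} Let $\gamma(\tau)$ be the M\"obius transformation solving
$$\partial_\tau\gamma=X\partial_\theta\gamma,\qquad\gamma(0)={\rm id},\qquad X=\omega(\tau)e^{i\theta}+\bar\omega(\tau)e^{-i\theta}.$$
By Lemma \ref{basic}(ii), $\tilde u=u\circ\gamma$ is holomorphic up to a constant and satisfies
$$\partial_\tau\tilde u=X\partial_\theta\tilde u-iD^{-1}\Nl(\tilde u)+\tilde e,\qquad\|\tilde e\|_{1/2}\le k^{-5}.$$
We choose $\omega$ so that $\tilde u_2$ remains zero, that is,
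$$i(\omega\tilde u_1+3\bar\omega\tilde u_3)+\big((\partial_\tau u)\circ\gamma\big)_2=0 .$$
As long as $|\tilde u_1|>3|\tilde u_3|$, this is an ordinary differential equation on the M\"obius group, smooth in $\gamma$ and piecewise continuous in $\tau$. Write
$$\tilde u=ae^{i\theta}+h,\qquad h=Ph .$$
In \eqref{four}, the coefficient equals $1$ as soon as one index equals $1$. Hence
\begin{align}
\dot a&=-i(|a|^2+2\|h\|_0^2)a-i(|h|^2h)_1+\tilde e_1,\label{eqa}\\
\omega a+3\bar\omega h_3&=a(|h|^2)_1+(|h|^2h)_2+i\tilde e_2,\label{eqom}\\
\dot h&=Lh-2i|a|^2D^{-1}h+Q+R,\label{eqh}
\end{align}
where $L=PX\partial_\theta$ and
$$Q=-iD^{-1}P\big(2ae^{i\theta}|h|^2+\bar ae^{-i\theta}h^2\big),\qquad R=-iD^{-1}P\Nl(h)+P\tilde e .$$
Since $X$ is real, $\Re\langle Lq,Dq\rangle=0$ for $q=Pq\in H^1$. Thus the linear part of \eqref{eqh} conserves $\|\cdot\|_{1/2}$.

\paragraph{The normal form.} For $j,l\ge3$ let
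$$\Omega(j,l)=1+\frac2{j+l-1}-\frac2j-\frac2l .$$
This function increases in both variables, so $\Omega\ge\Omega(3,3)=\frac1{15}$. Also $|\partial_j\Omega|\le2j^{-2}$ and $|\partial_l\Omega|\le2l^{-2}$. On functions with frequencies $\ge3$, define
$$B_1(f,g)_l=\frac1l\sum_{j\ge3}\frac{f_{j+l-1}\,\bar g_j}{\Omega(j,l)},\qquad B_2(f,g)_m=\frac1m\sum_{j+l-1=m}\frac{f_j\,g_l}{\Omega(j,l)}\qquad(l,m\ge3),$$
and put
$$B=\frac2{\bar a}B_1(h,h)-\frac1aB_2(h,h).$$
Let $B'$ be the real differential of $B$ with respect to $h$. Let $B''$ be its derivative with respect to $a$ in the direction $\dot a+i|a|^2a$. Differentiating each monomial and using \eqref{eqh}, we get
\begin{equation}\label{nf}
\dot B=-2i|a|^2D^{-1}B+Q+B'[Lh+Q+R]+B'' .
\end{equation}

\begin{lemma}\label{bil}
For $i=1,2$ and $-\frac12\le c\le1$,
\begin{align*}
\|B_i(f,g)\|_{1/2}&\lesssim\|f\|_c\|g\|_{1/2-c},\\
\|LB_i(f,g)-B_i(Lf,g)-B_i(f,Lg)\|_{1/2}&\lesssim|\omega|\,\|f\|_{1/4}\|g\|_{1/4}.
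\end{align*}
\end{lemma}

\begin{proof}
The coefficients of $B_i$ are $O(1/n)$, where $n$ is the output frequency. We apply the product rule $H^c\cdot H^{1/2-c}\subset H^{-1/2}$ to the functions with coefficients $|f_n|$ and $|g_n|$. This gives the first bound.

The second bound follows in the same way once we know that the coefficients of the commutator are $O(|\omega|/n)$. We have
$$(Lf)_n=i\omega(n-1)f_{n-1}+i\bar\omega(n+1)f_{n+1},\qquad f_2=0 .$$
For $B_2$, put $\chi(j,l,m)=1/(m\Omega(j,l))$. The coefficient of $i\omega f_jg_l$ or of $i\bar\omega f_jg_l$ at the frequency $m$ is, with the upper or lower sign respectively,
$$(m\mp1)\chi(j,l,m\mp1)-j\chi(j\pm1,l,m)-l\chi(j,l\pm1,m),\qquad j+l=m+1\mp1 .$$
By the bounds on $\Omega$, this is $(m-j-l)\chi(j,l,m)+O(1/m)=O(1/m)$.

For $B_1$, put $\chi(j,l)=1/(l\Omega(j,l))$. The coefficient of $i\omega f_m\bar g_j$ or of $i\bar\omega f_m\bar g_j$ at the frequency $l$ is
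$$(l\mp1)\chi(j,l\mp1)-m\chi(j,l)+j\chi(j\mp1,l),\qquad m=j+l-1\mp1 .$$
This is $(l-m+j)\chi(j,l)+O(1/l)=O(1/l)$.

A term is absent when its shifted index equals $2$. The unshifted index is then $3$, so the missing contribution is itself $O(1/n)$.
\end{proof}

\subsection{Building the fast wave}

Suppose that $\omega$ and $a$ are given on a subinterval $[0,\sigma_*]$ of $[0,\sigma_1]$, with $|\omega|\le\eps$ and $|a|^2\le2$. Put $Y=X/\eps$, so that $Y$ and all its $\theta$-derivatives are bounded by $2$. With $\kappa=\partial_\theta\phi$, consider
\begin{equation}\label{wkb}
\begin{aligned}
\partial_\sigma\phi&=Y\kappa-\frac{2\beta|a|^2}\kappa,&\phi(0)&=\theta,\\
\partial_\sigma b&=Y\partial_\theta b+\frac{2\beta|a|^2}\kappa\,\partial_\theta\Big(\frac b\kappa\Big)-i|b|^2b,&\qquad b(0)&=b_0 .
\end{aligned}
\end{equation}
The rays $\Theta(\sigma,\theta_0)$ of this system are given by
\begin{equation}\label{rays}
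\dot\Theta=-Y(\Theta)-2\beta|a|^2\kappa^{-2},\qquad\dot\kappa=Y'(\Theta)\kappa,\qquad(\Theta,\kappa)|_{\sigma=0}=(\theta_0,1).
\end{equation}

\begin{lemma}\label{eik}
The system \eqref{wkb} has a solution on $[0,\sigma_*]$, and $\phi(\sigma)$ is a diffeomorphism of $\Sc$. One has $e^{-2\sigma}\le\kappa\le e^{2\sigma}$, and each $\theta$-derivative of $\kappa$ and of $b$ is $\lp1$. Moreover, $m=\kappa\,\partial_{\theta_0}\Theta$ satisfies
$$|m-1|\le4\beta e^{4\sigma}\le\tfrac12,\qquad|b(\sigma,\Theta)|^2=b_0(\theta_0)^2/m\le2 .$$
\end{lemma}

\begin{proof}
The bound on $\kappa$ follows from \eqref{rays}. With $\ell=\partial_{\theta_0}\log\kappa$, we have
$$\dot\ell=Y''\partial_{\theta_0}\Theta,\qquad\dot m=4\beta|a|^2\ell/\kappa .$$
While $|m|\le2$, this gives $|\ell|\le2e^{2\sigma}$ and $|\dot m|\le16\beta e^{4\sigma}$. The bound on $m$ follows. So the rays do not cross, and the method of characteristics provides $\phi$.

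Since $\beta\kappa^{-2}\le1$, the equations for $(\Theta,\log\kappa)$ have bounded derivatives of every order along the rays. The $\theta_0$-derivatives of the solution are therefore $O(e^{C\sigma})\lp1$. Finally,
$$b(\sigma,\Theta)=b_0\,m^{-1/2}\exp\Big(-i\int_0^\sigma\frac{b_0^2}m\Big)$$
solves the second equation of \eqref{wkb} and has the stated properties.
\end{proof}

Set $H_0=\sqrt\eps\,be^{ik\phi}$ and $H=\Pi H_0$. Since $k\kappa\ge2k_0$, integrations by parts show that
\begin{equation}\label{nsp}
\|(1-\Pi)(ce^{ik\phi})\|_{H^2}\lp k^{-10}
\end{equation}
for every amplitude $c$ which is $\lp1$ together with its derivatives. In particular,
\begin{equation}\label{Hb}
\|H\|_{L^\infty}\le\tfrac32\sqrt\eps,\qquad\|H\|_c\lp k^{c-1}\quad(-\tfrac12\le c\le1).
\end{equation}

\begin{lemma}\label{resid}
One has
$$\dot H=LH-2i|a|^2D^{-1}H-iD^{-1}P\Nl(H)+e_H,\qquad\|e_H\|_{1/2}\lp k^{-7/2}.$$
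\end{lemma}

\begin{proof}
Let
$$H_1=\sqrt\eps\,\Big(\frac b{k\kappa}+\frac i{k^2\kappa}\partial_\theta\frac b\kappa\Big)e^{ik\phi}.$$
The system \eqref{wkb} implies the exact identity
$$\partial_\tau H_0=X\partial_\theta H_0-2i|a|^2H_1-i|H_0|^2H_0 .$$
We apply $\Pi$ to it. By \eqref{nsp}, the terms $\Pi X\partial_\theta H_0$ and $\Pi(|H_0|^2H_0)$ differ from $LH$ and $P(|H|^2H)$ by negligible errors. A direct computation gives $|DH_1-H_0|\lp k^{-3}$, so $\|\Pi H_1-D^{-1}H\|_{1/2}\lp k^{-7/2}$.

It remains to show that $F=P(\Nl(H)-D(|H|^2H))$ satisfies $\|F\|_{-1/2}\lp k^{-7/2}$. For $n\le k_0$, the minimum in \eqref{four} is $n$, so $F_n=0$. Thus it is enough to prove $\|F\|_0\lp k^{-3}$. By \eqref{lip} and \eqref{nsp}, this follows from
\begin{equation}\label{spm}
\big|\Nl(be^{ik\phi})-k\kappa|b|^2be^{ik\phi}\big|\lp1 .
\end{equation}
To prove \eqref{spm}, write $be^{ik\phi}=g\circ\phi$ with $g=\tilde be^{ik\theta}$ and $\tilde b=b\circ\phi^{-1}$. By Taylor's formula,
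$$\Big|\frac{\kappa(\theta)\kappa(\theta')}{|e^{i\phi(\theta)}-e^{i\phi(\theta')}|^2}-\frac1{d^2}\Big|\lp1 .$$
Hence $|\Nl(g\circ\phi)-\kappa\,\Nl(g)\circ\phi|\lp1$. Next, when $n+j=l+m$,
$$|S_{k+n,k+j,k+l,k+m}-k|\lesssim|j|+|l|+|m| .$$
Indeed, if the four indices are positive then $S$ is their minimum, and otherwise $k\lesssim|j|+|l|+|m|$. Therefore $|\Nl(g)-k|g|^2g|\lesssim(\sum\langle n\rangle|\tilde b_n|)^3\lp1$, which proves \eqref{spm}.
\end{proof}

\subsection{Long time approximation}

\begin{proposition}\label{main}
Let $u$ be a $k$-approximate solution on $[0,\sigma_1/\eps]$ with data \eqref{data}. The moving frame exists on this interval, with $|\omega|\le\eps$ and $\frac12\le|a|^2\le2$. If $(\phi,b)$ is the solution of \eqref{wkb} associated with these functions $\omega$ and $a$, then
\begin{align}
\big\|u\circ\gamma-ae^{i\theta}-\sqrt\eps\,be^{ik\phi}\big\|_{1/2}&\lp k^{-3/2},\label{c1}\\
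\Big|Y(\theta)-\frac1\pi\int_\Sc|b(\theta')|^2\cos(\theta-\theta')\,d\theta'\Big|&\lp k^{-1/2}.\label{c2}
\end{align}
\end{proposition}

\begin{proof}
We argue by continuity. Assume first that
\begin{equation}\label{bs1}
\tfrac12\le|a|^2\le2,\qquad\|h\|_{L^4}\le2\sqrt\eps,\qquad|(|h|^2)_1|\le\tfrac34\eps .
\end{equation}
Then the frame can be continued, and \eqref{eqa}, \eqref{eqom} give
\begin{equation}\label{mod}
|\omega-(|h|^2)_1|+\Big|\frac d{d\tau}|a|\Big|\lesssim\eps^{3/2},\qquad|\dot a+i|a|^2a|\lesssim\eps .
\end{equation}
In particular $|\omega|\le\eps$, so that $H$ is defined. Assume also that
\begin{equation}\label{bs2}
\|h-H\|_{1/2}\le k^{-5/4}.
\end{equation}
Both assumptions hold with strict inequalities at $\tau=0$, where $h=H$.

Let $q=h-H-B$. By \eqref{eqh}, \eqref{nf} and Lemma \ref{resid},
\begin{align*}
\dot q={}&Lq-2i|a|^2D^{-1}q-iD^{-1}P\big(\Nl(h)-\Nl(H)\big)\\
&+\big(LB-B'[Lh]\big)-B'[Q]-B'[R]-B''+P\tilde e-e_H .
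\end{align*}
The first two terms conserve $\|q\|_{1/2}$. The energy identity is justified because $q$ is bounded in $H^1$ and $\dot q$ is bounded in $L^2$. We estimate the other terms in $\|\cdot\|_{1/2}$.

By \eqref{Hb}, \eqref{bs2} and Lemma \ref{basic}(iii),
$$\|\Nl(h)-\Nl(H)\|_{-1/2}\lesssim\eps\|h-H\|_{1/2},\qquad\|R\|_{1/2}\lp k^{-5/2}.$$
We also have $\|h\|_{1/4}\lp k^{-3/4}$, $\|h\|_0\lp k^{-1}$ and $\|Q\|_1\lesssim\|h\|_{L^4}^2\lesssim\eps$. Lemma \ref{bil} and \eqref{mod} then give $\|B\|_{1/2}\lp k^{-3/2}$ and
\begin{align*}
\|LB-B'[Lh]\|_{1/2}+\|B''\|_{1/2}&\lesssim\eps\|h\|_{1/4}^2\lp k^{-7/2},\\
\|B'[R]\|_{1/2}&\lesssim\|h\|_0\|R\|_{1/2}\lp k^{-7/2},\\
\|B'[Q]\|_{1/2}&\lesssim\|h\|_{-1/2}\|Q\|_1\lesssim\eps\|h-H\|_{1/2}+\eta^{-C}k^{-7/2}.
\end{align*}
Since $h-H=q+B$, we conclude that
$$\frac d{d\tau}\|q\|_{1/2}\le C\eps\|q\|_{1/2}+\eta^{-C}k^{-7/2},\qquad\|q(0)\|_{1/2}\lp k^{-3/2}.$$
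The constant in front of $\eps$ does not depend on $\eta$. Gronwall's lemma on $[0,\sigma_1/\eps]$ therefore loses only $e^{C\sigma_1}\lp1$, and we get
\begin{equation}\label{gain}
\|h-H\|_{1/2}\lp k^{-3/2}.
\end{equation}
For $M_0$ large, this improves \eqref{bs2}. Together with \eqref{Hb}, it improves the $L^4$ bound in \eqref{bs1}. It also gives
$$\big|\eps^{-1}(|h|^2)_1-(|b|^2)_1\big|\lp k^{-1/2}.$$
As $0\le|b|^2\le2$, we have $|(|b|^2)_1|\le\frac2\pi<\frac34$, which improves the last bound in \eqref{bs1}. Finally, $|a|=1+O(\sigma_1\sqrt\eps)$ by \eqref{mod}. The bootstrap is closed. Now \eqref{c1} follows from \eqref{gain} and \eqref{nsp}, and \eqref{c2} follows from \eqref{mod}.
\end{proof}

\section{Growth of the norms}

In this section $k=\lceil\eta^{-M}\rceil$, where $M\ge M_0$ is large depending on $s$, and constants may depend on $s$. The data \eqref{data} satisfy $\|u(0)\|_1\le k$, so Propositions \ref{reduc} and \ref{main} can be combined. We always stop at $T=2n$, where $n$ is the largest integer such that $\eps\tau_n\le\sigma_1$. The corresponding value of $\sigma$ is $\sigma_1+o(1)$ as $\eta\to0$, and
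\begin{equation}\label{time}
T\simeq\sigma_1\eps^{-1}A^{-2}.
\end{equation}

\subsection{Building growing solutions near every finite energy solution}

Take $\beta=\eta$ and $\sigma_1=c_0\log(1/\eta)$, with $c_0\le\frac15$ a small constant. Choose $b_0$ supported in $[-\pi,0]$ and equal to $1$ on $[-\pi+\eta,-\eta]$, so that \eqref{param} holds. The next lemma says that the ground state moves along a geodesic.

\begin{lemma}\label{geo}
Define $\gamma^0(\sigma)$ by $\tan(\gamma^0/2)=e^{-2\sigma/\pi}\tan(\theta/2)$. If $c_0$ is small enough, then for $\sigma\le\sigma_1$,
$$\|u\circ\gamma^0-ae^{i\theta}\|_{1/2}\lesssim\eta^{1/2}.$$
\end{lemma}

\begin{proof}
The map $\gamma^0$ solves $\partial_\sigma\gamma^0=Y_0\partial_\theta\gamma^0$, where
$$Y_0=-\frac2\pi\sin\theta=\frac1\pi\int_{-\pi}^0\cos(\theta-\theta')\,d\theta' .$$
Let $E(\sigma)=|\Theta(\sigma,0)|+|\Theta(\sigma,-\pi)+\pi|$. By Lemma \ref{eik}, the $L^1$ distance between $|b|^2$ and the indicator function of $[-\pi,0]$ is $\lesssim E+\eta e^{4\sigma}$. Hence, by \eqref{c2},
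$$\|Y-Y_0\|_{L^\infty}\lesssim E+\eta e^{4\sigma}.$$
Since $Y_0$ vanishes at $0$ and $-\pi$, \eqref{rays} gives $\dot E\lesssim E+\eta e^{4\sigma}$. As $E(0)=0$, we obtain $\|Y-Y_0\|_{L^\infty}\lesssim\eta e^{C\sigma}$.

The matrices of $\gamma$ and $\gamma^0$ in $SU(1,1)$ solve linear differential equations whose coefficients are bounded and differ by $O(\eta e^{C\sigma})$. Therefore $\gamma^{-1}\circ\gamma^0$ is within $O(\eta e^{C'\sigma})$ of the identity, and this is $O(\eta^{1/2})$ for $c_0$ small. We conclude by \eqref{c1}, the bound $\|H_0\|_{1/2}\lp k^{-1/2}$ and the M\"obius invariance of the norm.
\end{proof}

\begin{proposition}\label{inst}
Let $\mathcal Y$ be as in Theorem \ref{thB}. There is $\nu>0$ such that for every $z\in\Hs^1$ one can find $z_\eta\in\Hs^1$ and $T_\eta$ with $\|z_\eta-z\|_{\mathcal Y}\to0$ and $T_\eta\to\infty$ as $\eta\to0$, and such that the solution with data $z_\eta$ satisfies
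$$\|\vec f(T_\eta)\|_{\mathcal Y}\ge T_\eta^{2\nu}$$
for $\eta$ small.
\end{proposition}

\begin{proof}
Recall that $\alpha=s-\frac12$. Put
$$\Lambda=e^{2\sigma_1/\pi}=\eta^{-2c_0/\pi},\qquad\lambda=k^{M'},\qquad A=\lambda^{-\alpha}\Lambda^{-\alpha/2},$$
with $M'=\max(10/\alpha,12/(1-s))$. Then $A\le k^{-10}$, $\lambda\ge k^{20}$ and $A\lambda^{1/2}=\lambda^{1-s}\Lambda^{-\alpha/2}\ge k^{11}$. So Proposition \ref{reduc} applies for $\eta$ small to
$$z_\eta=z+2A\Re u(0)\circ\theta_\lambda .$$

\emph{Size of the perturbation.} For any $g$, we have $\|g\circ\theta_\lambda\|_{1/2}=\|g\|_{1/2}$ and $\|g\circ\theta_\lambda\|_1\lesssim\lambda^{1/2}\|g\|_1$. By interpolation,
$$\|g\circ\theta_\lambda\|_s\lesssim\lambda^\alpha\|g\|_{1/2}^{2-2s}\|g\|_1^{2s-1}.$$
For $g=H(0)$, the product of the last two factors is $\lp k^{s-1}$ by \eqref{Hb}. It is at most $1$ for $M$ large, since $s<1$. By \eqref{emb},
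$$\|z_\eta-z\|_{\mathcal Y}\lesssim A\lambda^\alpha=\Lambda^{-\alpha/2}\to0 .$$

\emph{Size at time $T$.} We have $(\gamma^0)^{-1}\circ\theta_\lambda=\theta_{\lambda'}$ with $\lambda'=\lambda e^{2\sigma/\pi}\simeq\lambda\Lambda$. By Lemma \ref{geo}, the profile at time $T$ is $AF+Z_n$, where
$$\|F-\psi\|_{1/2}\lesssim\eta^{1/2},\qquad\psi=2\Re\big(ae^{i\theta_{\lambda'}}\big).$$
Let $|D|$ be the multiplier $|n|$ on $\T$. The function $e^{i\theta_{\lambda'}}$ has frequencies of one sign only, so $|\,|D|\psi\,|\lesssim J_{\lambda'}$. Also $|D|\psi$ has mean zero, and $\|\psi\|_{1/2}^2=2|a|^2\ge1$. Therefore
$$\frac12\le\langle F-F(0),|D|\psi\rangle\lesssim[F]_\alpha\int_\T|x|^\alpha J_{\lambda'}\,dx\lesssim[F]_\alpha(\lambda\Lambda)^{-\alpha}.$$
Moreover $[Z_n]_\alpha\lesssim\|Z_n\|_1\lesssim\E(z)^{1/2}$. By \eqref{emb},
$$\|\vec f(T)\|_{\mathcal Y}\ge c\Lambda^{\alpha/2}-C\E(z)^{1/2}.$$
By \eqref{time}, $T\to\infty$ and $T\le\eta^{-C}$ with $C$ depending only on $s$. Since $\Lambda$ is a fixed positive power of $1/\eta$, the result follows.
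\end{proof}

\subsection{Generic growth}

\begin{proof}[Proof of Theorem \ref{thB}]
For $N\ge1$, let $O_N^\pm$ be the set of data in $\mathcal Y$ for which there is $t>N$ such that the solution exists up to time $\pm t$ and
$$\|\vec f(\pm t)\|_{\mathcal Y}>Nt^\nu .$$
These sets are open by Proposition \ref{cauchy}. By Proposition \ref{inst}, the closure of $O_N^+$ contains $\Hs^1$, so $O_N^+$ is dense. The isometry $(f_0,f_1)\mapsto(f_0,-f_1)$ reverses time, so $O_N^-$ is dense too. By Baire's theorem, $\bigcap_N(O_N^+\cap O_N^-)$ is a dense $G_\delta$. Each of its elements has a global solution with the stated growth.
\end{proof}

\subsection{Growth above the energy}

\begin{proof}[Proof of Theorem \ref{thC}]
Take $\sigma_1=1$, and let $\beta$ be a small absolute constant. Choose $b_0$ supported in $[\pi-2\eta,\pi-\eta]$, with $\int b_0^2\simeq\eta$ and \eqref{param}. Now $\eps\simeq k^{-2}$, and $\kappa\simeq1$ and $\partial_\theta\gamma\simeq1$. Let $\lambda=k^{20}$, and take $M\ge2$ so large that $k^{s-1}\eta^{2s-1/2}\ge1$. Set
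$$A=c_1\delta\,\lambda^{1/2-s}k^{1-s}\eta^{1/2-2s},$$
where $c_1\le1$ is a small constant. Then $A\le k^{-10}$.

\emph{The data.} Let $G_0=2A\Re u(0)\circ\theta_\lambda$, with the constant chosen so that $G_0(1)=0$. Let $\chi$ be a smooth cut-off on $\T$, equal to $1$ for $|x|\le\frac12$ and supported in $|x|\le\frac34$. We take the data with profile $\chi G_0$. By \eqref{prof}, they belong to $C_c^\infty(B^3)$.

Since $J\lesssim1/\lambda$ for $|x|\ge\frac12$,
\begin{equation}\label{far}
\|\partial_x(g\circ\theta_\lambda)\|_{L^2(|x|\ge1/2)}\lesssim\lambda^{-1/2}\|g\|_1 .
\end{equation}
So $z=(\chi-1)G_0$ satisfies $\E(z)^{1/2}\lesssim Ak\lambda^{-1/2}$, and Proposition \ref{reduc} applies.

We have $|\partial_x^j\theta_\lambda|\lesssim\lambda^j\langle\lambda|x|\rangle^{-j-1}$ for $j\ge1$. The function $H_0(0)\circ\theta_\lambda$ is supported where $|x|\simeq(\lambda\eta)^{-1}$, and there $J\simeq\lambda\eta^2$. Its $j$-th derivative therefore has $L^2$ norm
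$$\lesssim k^{-1}(k\lambda\eta^2)^j(\lambda\eta)^{-1/2},\qquad j\ge0 .$$
By interpolation, its $H^s$ norm is $\lesssim\lambda^{s-1/2}k^{s-1}\eta^{2s-1/2}$. The rest, $u(0)-H_0(0)=e^{i\theta}-(1-\Pi)H_0(0)$, is bounded in every $C^j$ uniformly in $\eta$, because $k\ge\eta^{-2}$. It contributes $O(\lambda^{s-1/2})$. Hence, for $c_1$ small,
$$\|\vec f(0)\|_{H^s\times H^{s-1}}\le CA\lambda^{s-1/2}k^{s-1}\eta^{2s-1/2}\le\delta .$$

\emph{The solution at time $T$.} By \eqref{rays} and the equation for $\gamma$,
$$\frac d{d\sigma}\gamma\big(\sigma,\Theta(\sigma,\theta_0)\big)=-\frac{2\beta|a|^2\,\partial_\theta\gamma}{\kappa^2}\simeq-\beta .$$
Thus, for $\beta$ and then $\eta$ small, $b\circ\gamma^{-1}$ is supported at the final time in $[\pi-2,\pi-c\beta]$. This interval does not depend on $\eta$ and does not contain $\pi$. Consequently,
$$H_0\circ\gamma^{-1}\circ\theta_\lambda(x)=\sqrt\eps\,\hat b(\lambda x)\,e^{ik\hat\phi(\lambda x)},$$
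where $\hat b$ is supported in a fixed bounded interval on which $|\hat\phi'|\simeq1$, and the derivatives of $\hat b$ and $\hat\phi$ are $\lp1$.

Let $\Pi_*$ be the projection on the frequencies $|n|\ge c_2\lambda k$, with $c_2$ a small constant. By non-stationary phase, $1-\Pi_*$ sends the above function to one of norm $\lp k^{-10}$ in $\|\cdot\|_{1/2}$. The function $e^{i\gamma^{-1}\circ\theta_\lambda}$ is a Blaschke factor whose coefficients are $O(\lambda^{-1}e^{-c|n|/\lambda})$, so its image by $\Pi_*$ is exponentially small in $k$. Finally, by Lemma \ref{eik} and \eqref{nsp},
$$\|2\Re H_0\|_{1/2}^2\gtrsim k\eps\|b\|_{L^2}^2\gtrsim\eta/k .$$
Put $G=2A\Re u(\tau_n)\circ\theta_\lambda$. By \eqref{c1} and M\"obius invariance, for $M$ large,
$$\|\Pi_*G\|_{1/2}\gtrsim A(\eta/k)^{1/2},\qquad\text{hence}\qquad\|\Pi_*\partial_xG\|_{L^2}\gtrsim A(\lambda\eta)^{1/2}.$$
At time $T$ we have $\frac12(w_t+w_r)=\partial_x(G+Z_n)$. By \eqref{far} and the bound on $Z_n$, the function $\frac12\chi(w_t+w_r)$ differs from $\partial_xG$ by $O(Ak\lambda^{-1/2})$ in $L^2$, which is negligible. The $H^a(\R^3)$ norm of a radial function is a constant times the $H^a(\R)$ norm of the odd extension of its product with $r$. Therefore
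$$\|\vec f(T)\|_{H^s\times H^{s-1}(B^3)}\gtrsim\|\chi(w_t+w_r)\|_{H^{s-1}}\gtrsim(\lambda k)^{s-1}A(\lambda\eta)^{1/2}=c_1\delta\,\eta^{1-2s}.$$
This exceeds $K$ for $\eta=c(\delta/K)^{1/(2s-1)}$ with $c$ small. With this choice, $k$ and $1/A$ are bounded by powers of $1/\eta$, so \eqref{time} gives $T\le C(K/\delta)^C$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BBE} A.~Biasi, P.~Bizo\'n, O.~Evnin, \emph{Solvable cubic resonant systems}, Comm. Math. Phys. 369 (2019).

\bibitem{BCE} P.~Bizo\'n, B.~Craps, O.~Evnin, D.~Hunik, V.~Luyten, M.~Maliborski, \emph{Conformal flow on $S^3$ and weak field integrability in AdS$_4$}, Comm. Math. Phys. 353 (2017); arXiv:1608.07227.

\bibitem{BHP} P.~Bizo\'n, D.~Hunik-Kostyra, D.~Pelinovsky, \emph{Ground state of the conformal flow on $\mathbb S^3$}, Comm. Pure Appl. Math. 72 (2019); arXiv:1706.07726.

\bibitem{B96} J.~Bourgain, \emph{On the growth in time of higher Sobolev norms of smooth solutions of Hamiltonian PDE}, Int. Math. Res. Not. (1996).

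\bibitem{B98} J.~Bourgain, \emph{Refinements of Strichartz' inequality and applications to 2D-NLS with critical nonlinearity}, Int. Math. Res. Not. (1998).

\bibitem{B00} J.~Bourgain, \emph{Problems in Hamiltonian PDE's}, Geom. Funct. Anal., Special Volume (2000).

\bibitem{BB} J.~Bourgain, A.~Bulut, \emph{Invariant Gibbs measure evolution for the radial nonlinear wave equation on the 3d ball}, J. Funct. Anal. 266 (2014).

\bibitem{BT} N.~Burq, N.~Tzvetkov, \emph{Random data Cauchy theory for supercritical wave equations I, II}, Invent. Math. 173 (2008).

\bibitem{Ch1} X.~Chen, \emph{Infinite cascades for the defocusing cubic nonlinear Schr\"odinger equation on the square torus}, arXiv:2611.24906.

\bibitem{Ch2} X.~Chen, \emph{Infinite cascades for the defocusing cubic half-wave equation on the torus}, arXiv:2609.24930.

\bibitem{CKSTT} J.~Colliander, M.~Keel, G.~Staffilani, H.~Takaoka, T.~Tao, \emph{Transfer of energy to high frequencies in the cubic defocusing nonlinear Schr\"odinger equation}, Invent. Math. 181 (2010).

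\bibitem{GG} P.~G\'erard, S.~Grellier, \emph{The cubic Szeg\H{o} equation and Hankel operators}, Ast\'erisque 389 (2017).

\bibitem{GLPR} P.~G\'erard, E.~Lenzmann, O.~Pocovnicu, P.~Rapha\"el, \emph{A two-soliton with transient turbulent regime for the cubic half-wave equation on the real line}, Ann. PDE 4 (2018).

\bibitem{GK} M.~Guardia, V.~Kaloshin, \emph{Growth of Sobolev norms in the cubic defocusing nonlinear Schr\"odinger equation}, J. Eur. Math. Soc. 17 (2015).

\bibitem{Ha} Z.~Hani, \emph{Long-time instability and unbounded Sobolev orbits for some periodic nonlinear Schr\"odinger equations}, Arch. Ration. Mech. Anal. 211 (2014).

\bibitem{KM} C.~Kehle, G.~Moschidis, \emph{Weakly turbulent dynamics on Schwarzschild-AdS black hole spacetimes}, arXiv:2604.12118.

\bibitem{MM} A.~Maspero, F.~Murgante, \emph{One dimensional energy cascades in a fractional quasilinear NLS}, preprint (2024).

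\bibitem{Sh} J.~Shatah, \emph{Normal forms and quadratic nonlinear Klein--Gordon equations}, Comm. Pure Appl. Math. 38 (1985).

\bibitem{dS} A.-S.~de Suzzoni, \emph{Invariant measure for the cubic wave equation on the unit ball of $\R^3$}, Dyn. Partial Differ. Equ. 8 (2011), 127--147.

\end{thebibliography}

\end{document}
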